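\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\wn}{\mathrm{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Neumann and Dirichlet eigenvalues in hyperbolic space]
{On the Levine-Weinberger inequality in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a domain in hyperbolic space the Neumann and Dirichlet eigenvalues satisfy
$\mu_{k+1}\leq\lambda_k$, by a theorem of Mazzeo from 1991. We prove that
$\mu_{k+2}\leq\lambda_k$ for every $k$ and every bounded open subset of $\Hy^d$,
$d\geq2$. This establishes the Levine-Weinberger inequality in the hyperbolic
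plane, where the shift by two is optimal, with no assumption on convexity,
topology or boundary regularity. We use Dirac operators with constant
coefficients on Minkowski space to construct a family of spinor-valued trial
spaces. If the inequality failed, a winding number of this family would have to
take two different values.
\end{abstract}

\maketitle

\section{Introduction}

The Neumann eigenvalues $0=\mu_1\leq\mu_2\leq\ldots$ of a bounded domain lie
further below its Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\ldots$ than
the inclusion of form domains alone would suggest. For a convex domain in $\R^d$
one has
\begin{gather}\label{LW}
 \mu_{k+d}\leq\lambda_k,\qquad k\geq1,
\end{gather}
as was shown by Payne \cite{Pay} for $d=2$ and by Levine and Weinberger \cite{LW}
in general. It is conjectured that convexity is unnecessary (see \cite{LW,BLP}
and \cite[Conjecture 3.2.42]{LMP}). Without convexity Friedlander \cite{Fri} and
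Filonov \cite{Fil} proved
\begin{gather}\label{Fr}
 \mu_{k+1}\leq\lambda_k,\qquad k\geq1.
\end{gather}
Rohleder \cite{Roh,Roh2} obtained (\ref{LW}) for simply connected Lipschitz
domains in $\R^2$; see also \cite{FGM}, and \cite{TZ,Fil2} for the comparison of
$\mu_3$ with $\lambda_1$ on general Euclidean domains.

Much less is known in hyperbolic space $\Hy^d$. Mazzeo \cite{Maz} proved that
(\ref{Fr}) remains true there. The stronger Euclidean inequalities for general
$k$ depend on parallel vector fields, which are used either to differentiate
Dirichlet eigenfunctions or to turn them into vector fields. Hua, M\"unch and
Zhang \cite{HMZ} took up the problem of extending (\ref{LW}) to curved surfaces.
For a class of surfaces which includes $\Hy^2$ they proved
$\mu_{3-b_1}\leq\lambda_1$, where $b_1$ is the first Betti number of the domain.
Their argument is confined to $k=1$, because a moving frame produces a cross term
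that vanishes for the ground state but not for combinations of higher
eigenfunctions.

Our main result, Theorem \ref{main}, is the inequality
\begin{gather}\label{ours}
 \mu_{k+2}\leq\lambda_k,\qquad k\geq1,
\end{gather}
for all bounded open sets in $\Hy^d$, $d\geq2$. For $d=2$ this settles the
problem: (\ref{LW}) holds on every bounded domain in the hyperbolic plane, and no
larger shift is possible. For $d\geq3$ it improves Mazzeo's inequality, but it
does not reach the shift $d$.

The proof replaces the missing parallel fields by the translations of the
ambient Minkowski space. If functions on $\Hy^d$ are extended with the degree of
homogeneity of the principal series, then $\|\nabla u\|^2-\lambda\|u\|^2$ becomes
the quadratic form of the flat wave operator, and one may integrate by parts as
in flat space. We apply to a spinor-valued Dirichlet function the inverse of the
spatial Dirac operator of a Lorentz frame, followed by the time derivative. This
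does not increase the quadratic form, even after a power of the time coordinate
has been added. The result is a family of trial spaces indexed by the points of
$\Hy^d$, with one further parameter if $d$ is odd. At infinity they converge to
the span of the Dirichlet eigenfunctions and one plane wave, which is the
hyperbolic version of the trial space in \cite{Fil}. In the limit, however, each
Dirichlet eigenfunction is twisted by the Bott element of \cite{ABS}. The sign of
this twist depends on the choice of the spinor module, and this is incompatible
with there being only $k+1$ Neumann eigenvalues below $\lambda$. The use of a
topological argument over a family of M\"obius transformations goes back to
Szeg\H{o} \cite{Sze} and Hersch \cite{Her}. The description of the principal
series by homogeneous functions is classical (see \cite{GGV}).

\section{Hyperbolic space}

Let $d\geq2$ and $n=d+1$. Write the points of $\R^n$ as $X=(X_0,X')$ with
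$X'\in\R^d$, and let $\Sigma$ be the Euclidean unit sphere in $\R^n$. We realize
$\Hy^d$ as the hyperboloid $X_0^2-|X'|^2=1$ inside the open cone
$\mathcal{C}=\{X_0>|X'|\}$. Throughout, $\Omega\subset\Hy^d$ is a non-empty
bounded open set. We put
\begin{gather*}
 \mu_j=\inf_{\substack{V\subset H^1(\Omega)\\ \dim V=j}}\;
 \max_{0\neq u\in V}\frac{\|\nabla u\|^2}{\|u\|^2},
\end{gather*}
and define $\lambda_j$ in the same way with $H^1_0(\Omega)$. Here and below
$\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\Omega)$. The $\mu_j$ are the
Neumann eigenvalues whenever the Neumann spectrum is discrete, for instance if the
boundary is Lipschitz. We recall that $\lambda_1\geq(d-1)^2/4$ (see \cite{McK}).

Fix $\lambda>(d-1)^2/4$ and set
\begin{gather*}
 Q(u)=\|\nabla u\|^2-\lambda\|u\|^2,\qquad
 \alpha=\frac{d-1}{2}+\I\sqrt{\lambda-\frac{(d-1)^2}{4}}.
\end{gather*}
Thus $|\alpha|^2=\lambda$ and $\mathrm{Re}\,\alpha=\frac n2-1$. We allow functions
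with values in a finite dimensional Hilbert space with inner product
$\langle\cdot,\cdot\rangle$. For these, $Q$ is the sum of its values on the
components.

We identify $u\in H^1(\Omega)$ with its extension to the cone over $\Omega$ that
is homogeneous of degree $-\alpha$. Elements of $H^1_0(\Omega)$ are extended
further by zero to $\R^n$. Let $D_j=-\I\,\partial/\partial X_j$. If $\rho$ denotes
the Lorentzian distance from the origin, the Minkowski metric on $\mathcal{C}$ is
$-d\rho^2+\rho^2g_{\Hy^d}$, and $\partial_\rho u=-\alpha u$ at $\rho=1$.
Therefore,
\begin{gather}\label{wave}
 Q(u)=\sum_{j=1}^d\|D_ju\|^2-\|D_0u\|^2.
\end{gather}

If $G$ is homogeneous of degree $-n$, then the contraction of $G\,dX$ with the
Euler field descends to the space of rays. Its integral can be computed on either
of the two cross sections $\Sigma$ and $\Hy^d$, so that
\begin{gather}\label{section}
 \int_\Sigma G\,d\theta=\int_\Omega G\,dV
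\end{gather}
whenever $G$ vanishes outside the cone over $\Omega$. This applies to
$G=\langle F,F'\rangle$ if $F$ and $F'$ have degree $-\alpha-1$. Moreover, if
$H\in W^{1,1}_{loc}(\R^n\setminus0)$ is homogeneous of degree $1-n$, then
$\int_\Sigma\partial_jH\,d\theta=0$. To see this, integrate $\partial_jH$ over
$1<|X|<2$ and note that the two boundary terms cancel. Taking
$H=\langle F,\phi\rangle$ gives
\begin{gather}\label{parts}
 (F,D_j\phi)=(D_jF,\phi),\qquad 0\leq j\leq d,
\end{gather}
for $\phi\in H_0^1(\Omega)$ and every $F\in C^\infty(\mathcal{C})$ of degree
$-\alpha-1$.

\section{The Fourier transform and the Clifford factorization}

In view of (\ref{wave}) we put $q(\xi)=|\xi'|^2-\xi_0^2$ and split the sphere into
\begin{gather*}
 \Sigma_-=\{\xi\in\Sigma:q(\xi)\leq0\},\qquad
 \Sigma_+=\{\xi\in\Sigma:q(\xi)>0\}.
\end{gather*}
Note that the Euclidean product $X\cdot\xi$ does not vanish for $X\in\mathcal{C}$
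and $\xi\in\Sigma_-$.

\subsection{The transform of homogeneous functions}

We use the normalization
$\hat F(\xi)=(2\pi)^{-n/2}\int e^{-\I X\cdot\xi}F(X)\,dX$. Let
$0<\mathrm{Re}\,\beta<n$. A function $F\in L^1(\Sigma)$, extended with degree
$-\beta$, is a tempered distribution which depends continuously on $F$. Its
transform is homogeneous of degree $\beta-n$.

\begin{pro}\label{fourier}
\textup{(a)} If $\mathrm{Re}\,\beta=\frac n2$, the Fourier transform is unitary on
$L^2(\Sigma)$. If $\mathrm{Re}\,\beta=\frac n2-1$, it is an isomorphism from
$H^1(\Sigma)$ onto $L^2(\Sigma)$.

\textup{(b)} Let $F\in L^1(\Sigma)$ be supported in a closed set $K$. On the open
set of those $\xi$ for which $\theta\cdot\xi\neq0$ for all $\theta\in K$ one has
\begin{gather*}
 \hat F(\xi)=(2\pi)^{-n/2}\,\Gamma(n-\beta)
 \int_K F(\theta)(\I\,\theta\cdot\xi)^{\beta-n}\,d\theta .
\end{gather*}
\end{pro}
\begin{proof}
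By Bochner's formula (\cite{SW}, Chapter IV, Theorem 4.1) the transform multiplies
a spherical harmonic of degree $l$ by
\begin{gather*}
 \I^{-l}\,2^{\frac n2-\beta}\,
 \Gamma\Big(\frac{l+n-\beta}{2}\Big)\Big/\Gamma\Big(\frac{l+\beta}{2}\Big).
\end{gather*}
If $\mathrm{Re}\,\beta=\frac n2$, this number has modulus one. If
$\mathrm{Re}\,\beta=\frac n2-1$, it is non-zero, and its modulus is comparable to
$1+l$ by Stirling's formula. This proves (a). For (b), compute the transform of
$e^{-\varepsilon|X|}F$ in polar coordinates. One obtains the stated integral with
$\varepsilon+\I\,\theta\cdot\xi$ in place of $\I\,\theta\cdot\xi$, and it remains
to let $\varepsilon\to0$.
\end{proof}

Let $\mathcal{E}=L^1(\Sigma_-)\oplus L^2(\Sigma_+)$. For $a\in\mathcal{E}$, extend
$a$ with degree $\alpha-n$, and let $Ra$ be the restriction of its inverse Fourier
transform to the cone over $\Omega$. Part (a) applies to the component of $a$ on
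$\Sigma_+$. By part (b) the component on $\Sigma_-$ is transformed by a kernel
that is smooth for $X\in\mathcal{C}$. Hence
\begin{gather*}
 R:\mathcal{E}\to H^1(\Omega)
\end{gather*}
is bounded.

Conversely, let $\phi\in H^1_0(\Omega)$. Then $\hat\phi\in L^2(\Sigma)$ and
$R\hat\phi=\phi$. Since $\overline\Omega$ is a compact subset of $\mathcal{C}$,
part (b) shows that $\hat\phi$ is bounded on $\Sigma_-$. The derivatives of $\phi$
have degree $-\alpha-1$ and are integrable near the origin, so
$\phi\in W^{1,1}_{loc}(\R^n)$ and $\widehat{D_j\phi}=\xi_j\hat\phi$. In
particular,
\begin{gather}\label{Qphi}
 Q(\phi)=\int_\Sigma q\,|\hat\phi|^2 .
\end{gather}

\begin{cor}\label{parseval}
Let $\ell,\ell'$ be matrix-valued linear forms on $\R^n$, and let
$a\in\mathcal{E}$ and $\phi\in H^1_0(\Omega)$ be vector-valued. Then
\begin{gather}
 \|\ell(D)Ra\|^2\leq\int_\Sigma|\ell a|^2,\label{bessel}\\
 \big(\ell(D)Ra,\ell'(D)\phi\big)
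 =\int_\Sigma\langle\ell a,\ell'\hat\phi\rangle .\label{pairing}
\end{gather}
\end{cor}
\begin{proof}
The function $\ell(D)Ra$ is a restriction of the inverse transform of $\ell a$,
whose degree has real part $-\frac n2$. If $\ell a\in L^2(\Sigma)$, both statements
therefore follow from Proposition \ref{fourier}(a) and (\ref{section}), because
$\ell'(D)\phi$ vanishes almost everywhere outside the cone over $\Omega$.
Otherwise (\ref{bessel}) is trivial. Both sides of (\ref{pairing}) are continuous
in $a\in\mathcal{E}$, since $\hat\phi$ is bounded on $\Sigma_-$, and
$L^2(\Sigma)$ is dense in $\mathcal{E}$.
\end{proof}

\subsection{The Lorentz frames}

Let $\Ball$ be the closed unit ball in $\R^d$. For $y\in\Ball$ put
$c=\sqrt{1-|y|^2}$ and consider the symmetric matrix
\begin{gather*}
 L^y=\begin{pmatrix}1&-y^T\\ -y&c\,\mathrm{Id}+\dfrac{yy^T}{1+c}\end{pmatrix}.
\end{gather*}
It is continuous on $\Ball$, and for $|y|<1$ it is $c$ times the Lorentz boost
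with velocity $y$. We write $L^y\xi=(L_0,L')=(L_0,L_1,\ldots,L_d)$ and regard the
$L_j$ as linear forms in $\xi$. One has
\begin{gather}
 L^yL^{-y}=c^2\,\mathrm{Id},\qquad |L'|^2-L_0^2=c^2q,\label{boost}\\
 L_0=\xi_0-y\cdot\xi',\qquad L'=-yL_0\quad\mbox{if }|y|=1.\label{infinity}
\end{gather}

\subsection{The Dirac symbols}\label{symbols}

Let $2r$ be the even one of the numbers $d$ and $d+1$. On $\Sp=\C^{2^{r-1}}$ choose
$2r-1$ anticommuting hermitian involutions $\gamma_2,\ldots,\gamma_{2r}$. For $r=1$
this means $\gamma_2=\pm1$. Set
\begin{gather*}
 \gamma(x)=x_1+\I\sum_{j=2}^{2r}x_j\gamma_j,\qquad x\in\R^{2r},
\end{gather*}
so that $\gamma(x)^*\gamma(x)=|x|^2$.

We need a parameter space $\mathcal{P}$ of dimension $2r$, and on it a number
$\kappa\in[0,1]$ and a skew-hermitian matrix $Z$. If $d$ is even, we take
\begin{gather*}
 \mathcal{P}=\Ball,\qquad\kappa=1,\qquad Z=0.
\end{gather*}
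If $d$ is odd, let
\begin{gather*}
 \Lambda=\{(\kappa,\sigma,\tau)\in S^2:\ \kappa\geq0,\ \sigma\geq0,\
 \kappa\sigma=0\}.
\end{gather*}
This is a union of two half circles with common end points, and hence a
topological circle. In this case we take
\begin{gather*}
 \mathcal{P}=\Ball\times\Lambda,\qquad Z=\I(\sigma\gamma_2+\tau\gamma_{d+1}).
\end{gather*}
In both cases the boundary $\partial\mathcal{P}$ is given by $|y|=1$, and
\begin{gather}\label{Z}
 Z^2=-(1-\kappa^2),\qquad\kappa\,(Z\gamma_j+\gamma_jZ)=0,\quad2\leq j\leq d.
\end{gather}

For $p\in\mathcal{P}$ define the $\mathrm{End}(\Sp)$-valued linear forms
\begin{gather*}
 A=L_0-ZL_1,\qquad B=L_1+ZL_0,\qquad C=B+\I\kappa\sum_{j=2}^d\gamma_jL_j .
\end{gather*}
For even $d$ and $|y|<1$, the operators $A(D)$ and $C(D)$ are multiples of the time
derivative and of the spatial Dirac operator in the frame with velocity $y$. By
(\ref{Z}) the products $A^*A=AA^*=\nu$ and $C^*C=CC^*=h$ are scalar, with
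\begin{gather}
 \nu=L_0^2+(1-\kappa^2)L_1^2,\nonumber\\
 h=L_1^2+(1-\kappa^2)L_0^2+\kappa^2\sum_{j=2}^dL_j^2
  =B^*B+\kappa^2\sum_{j=2}^dL_j^2,\label{h}\\
 h-\nu=\kappa^2c^2q .\label{hnu}
\end{gather}
For $u_0,u_1\in\Sp$ one has
$|u_1+Zu_0|^2-|u_0-Zu_1|^2=\kappa^2(|u_1|^2-|u_0|^2)$. Together with (\ref{wave})
and (\ref{boost}) this gives, for all $u\in H^1(\Omega;\Sp)$,
\begin{gather}\label{split}
 \kappa^2c^2Q(u)=\|B(D)u\|^2+\kappa^2\sum_{j=2}^d\|L_j(D)u\|^2-\|A(D)u\|^2 .
\end{gather}

The polynomial $h$ is never identically zero, since $h\geq L_1^2$ if $|y|<1$ and
$h=\nu\geq L_0^2$ if $|y|=1$. So for every $p$ the multiplier
\begin{gather*}
 M_p=A^*C^{-1}
\end{gather*}
is defined almost everywhere on $\Sigma$. It is $\sqrt{\nu/h}$ times a unitary
matrix.

Finally, let $t=X_0+y\cdot X'$ and $s$ be the components of $L^{-y}X$ with indices
$0$ and $1$. On $\mathcal{C}$ we have $t>0$, so the normal matrix $t-Zs$ has its
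spectrum in the right half plane. Using the principal branch we set
\begin{gather*}
 e_p=(t-Zs)^{-\alpha}\in C^\infty(\mathcal{C};\mathrm{End}(\Sp)).
\end{gather*}
This function has degree $-\alpha$ and depends continuously on $p$. If $|y|<1$, then
by (\ref{boost}) the $L_j(D)$ are $-\I c^2$ times the partial derivatives in the
coordinates $L^{-y}X$. Hence
\begin{gather}\label{kernel}
 B(D)e_p=0,\qquad L_j(D)e_p=0,\quad2\leq j\leq d.
\end{gather}
Since $A(D)$ commutes with $B(D)$ and with the $L_j(D)$, it follows that
\begin{gather}\label{kernel2}
 C(D)A(D)e_p=0 .
\end{gather}

\section{A family of trial spaces}

For $p\in\mathcal{P}$, $\phi\in H^1_0(\Omega;\Sp)$ and $v\in\Sp$ our trial function
is
\begin{gather*}
 W_p(\phi,v)=R(M_p\hat\phi)+e_p\,v .
\end{gather*}
The multiplier may have a pole in $\Sigma_-$. We first check that this causes no
difficulty, even when the pole approaches the light cone.

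\begin{pro}\label{continuity}
For fixed $\phi$ the map $p\mapsto M_p\hat\phi$ is continuous from $\mathcal{P}$ to
$\mathcal{E}\otimes\Sp$. Consequently, $W_p(\phi,v)$ belongs to $H^1(\Omega;\Sp)$
and depends continuously on $p\in\mathcal{P}$.
\end{pro}
\begin{proof}
Let $p_i\to p$. Then $M_{p_i}\to M_p$ wherever the polynomial $h$ belonging to $p$
does not vanish, and so almost everywhere. On $\Sigma_+$ we have $\nu\leq h$ by
(\ref{hnu}). Dominated convergence gives convergence of $M_{p_i}\hat\phi$ in
$L^2(\Sigma_+)$.

On $\Sigma_-$ we use the coordinate $\eta=\xi'/\xi_0\in\Ball$ on each of the two
components. In this coordinate $d\theta$ is comparable to Lebesgue measure. We
claim that almost everywhere
\begin{gather}\label{pole}
 \sqrt{\nu/h}\leq3\sqrt2\,|\eta-y|^{-1}.
\end{gather}
If $|y|=1$, this is clear because $\nu=h$. Let $|y|<1$ and $|\eta|<1$. By
(\ref{boost}) we have $|L'|\leq|L_0|$, which implies $\nu\leq2L_0^2$ and
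$h\geq|L'|^2$. Moreover,
\begin{gather*}
 1-\frac{|L'|^2}{L_0^2}=\frac{(1-|y|^2)(1-|\eta|^2)}{(1-y\cdot\eta)^2}
 =\frac1{\cosh^2\mathrm{dist}(y,\eta)},
\end{gather*}
where the distance is that of the Klein model. The Klein metric dominates the
Euclidean one, and $\tanh\varrho\geq\varrho/3$ for $0\leq\varrho\leq2$. Thus
$|L'|/|L_0|\geq|\eta-y|/3$, which proves (\ref{pole}).

As $d\geq2$ and $\hat\phi$ is bounded on $\Sigma_-$, the functions
$M_{p_i}\hat\phi$ are bounded in $L^{3/2}(\Sigma_-)$. They are therefore uniformly
integrable, and they converge in $L^1(\Sigma_-)$ by Vitali's theorem.
\end{proof}

\begin{pro}\label{energy}
For all $p\in\mathcal{P}$, $\phi\in H^1_0(\Omega;\Sp)$ and $v\in\Sp$,
\begin{gather*}
 Q(W_p(\phi,v))\leq Q(\phi).
\end{gather*}
\end{pro}
\begin{proof}
Suppose first that $|y|<1$ and $\kappa>0$. Put
\begin{gather*}
 u=W_p(\phi,v),\qquad f=C^*(D)\phi,\qquad J=\int_\Sigma\nu\,|\hat\phi|^2 .
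\end{gather*}
By (\ref{kernel}) the summand $e_pv$ does not contribute to the positive terms in
(\ref{split}). Using (\ref{bessel}) and (\ref{h}) we get
\begin{gather}\label{upper}
 \|B(D)u\|^2+\kappa^2\sum_{j=2}^d\|L_j(D)u\|^2
 \leq\int_\Sigma h\,|M_p\hat\phi|^2=J .
\end{gather}
By (\ref{parts}) and (\ref{kernel2}),
\begin{gather*}
 \big(A(D)e_pv,f\big)=\big(C(D)A(D)e_pv,\phi\big)=0 .
\end{gather*}
Hence (\ref{pairing}) gives
\begin{gather*}
 \big(A(D)u,f\big)
 =\int_\Sigma\langle AA^*C^{-1}\hat\phi,C^*\hat\phi\rangle=J .
\end{gather*}
From (\ref{hnu}) and (\ref{Qphi}) we also have
\begin{gather*}
 \|f\|^2=\int_\Sigma h\,|\hat\phi|^2=J+\kappa^2c^2Q(\phi).
\end{gather*}
Expanding $\|A(D)u-f\|^2\geq0$ now yields
\begin{gather}\label{lower}
 \|A(D)u\|^2\geq2J-\|f\|^2=J-\kappa^2c^2Q(\phi).
\end{gather}
We insert (\ref{upper}) and (\ref{lower}) into (\ref{split}) and divide by
$\kappa^2c^2$. This proves the inequality for these parameters.

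By Proposition \ref{continuity} the inequality extends to their closure. This is
all of $\mathcal{P}$ if $d$ is even, and the part $\sigma=0$ if $d$ is odd. For the
remaining parameters $\kappa=0$, so $C=B$, and the only matrix that enters $M_p$ and
$e_p$ is $Z$. The hermitian involution $-\I Z$ anticommutes with the involution
$\tau\gamma_2-\sigma\gamma_{d+1}$ and hence has trace zero, as does $\gamma_{d+1}$.
Thus $Z=g(\I\gamma_{d+1})g^{-1}$ for some unitary matrix $g$, and
\begin{gather*}
 W_p(\phi,v)=g\,W_{p'}(g^{-1}\phi,g^{-1}v),\qquad p'=(y,(0,0,1)).
\end{gather*}
The inequality is known at $p'$, and $Q$ is invariant under constant unitary
matrices.
\end{proof}

On $\partial\mathcal{P}$ the trial functions are explicit. By (\ref{infinity}) we
have $A^*=L_0(1-y_1Z)$, $C=L_0\,\gamma(x(p))$ and $s=y_1t$, where
\begin{gather}\label{x}
 x(p)=\begin{cases}
 -y,&d\mbox{ even},\\
 (-y_1,\ \sigma-\kappa y_2,\ -\kappa y_3,\ldots,-\kappa y_d,\ \tau),&d\mbox{ odd}.
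 \end{cases}
\end{gather}
Note that $|x(p)|\geq1$, since $h\geq L_0^2$. The multiplier is a constant matrix
here, and therefore
\begin{gather}\label{boundary}
 W_p(\phi,v)=(1-y_1Z)\,\gamma(x(p))^{-1}\phi+\psi_y\,(1-y_1Z)^{-\alpha}v,
 \qquad p\in\partial\mathcal{P},
\end{gather}
with the scalar plane wave $\psi_y=(X_0+y\cdot X')^{-\alpha}$.

\section{The eigenvalue inequality for the Laplace-Beltrami operator}

We will compare the family $W_p$ with a spectral subspace of the Neumann Laplacian.
The comparison rests on the fact that the factor $\gamma(x(p))$ in
(\ref{boundary}) is topologically non-trivial.

\subsection{The winding number}

Let $N$ be a closed oriented manifold of dimension $2r-1$. The form
$\mathrm{tr}\,(g^{-1}dg)^{2r-1}$ on $GL(m,\C)$ is closed. For a continuous map
$F:N\to GL(m,\C)$ let $\wn(F)$ be the value on $[N]$ of the pull-back of its
cohomology class. Then $\wn$ is a homotopy invariant, and it vanishes if $F$ extends
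to a compact oriented manifold with boundary $N$. Moreover,
\begin{gather}\label{additive}
 \wn(F\oplus F')=\wn(F)+\wn(F'),\qquad\wn(FF')=\wn(F)+\wn(F').
\end{gather}
The second identity follows from the first because $FF'\oplus1$ is homotopic to
$F\oplus F'$.

\begin{pro}\label{bott}
The map $\gamma\circ x:\partial\mathcal{P}\to GL(\Sp)$ has non-zero winding number.
This number changes sign if $\gamma_{2r}$ is replaced by $-\gamma_{2r}$.
\end{pro}
\begin{proof}
We have $\wn(\gamma\circ x)=\deg(x/|x|)\cdot\wn(\gamma|_{S^{2r-1}})$. The map $x$
does not involve the matrices $\gamma_j$, and changing the sign of $\gamma_{2r}$
composes $\gamma$ with a reflection. This gives the second statement. It remains to
show that both factors are non-zero.

Let $v_1,\ldots,v_{2r}$ be an orthonormal basis of $\R^{2r}$. Polarizing
$\gamma(x)^*\gamma(x)=|x|^2$ shows that the $2r-1$ matrices
$K_j=\gamma(v_1)^{-1}\gamma(v_j)$, $j\geq2$, anticommute and have square $-1$. A
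module of dimension $2^{r-1}$ over the complex Clifford algebra on $2r-1$ generators
is irreducible (see \cite{ABS}). So the central element $K_2\cdots K_{2r}$ is a
non-zero scalar. At the point $v_1$ the form
$\mathrm{tr}\,(\gamma^{-1}d\gamma)^{2r-1}$ takes on the tangent vectors
$v_2,\ldots,v_{2r}$ the value $(2r-1)!\,\mathrm{tr}(K_2\cdots K_{2r})$. As the square
of $K_2\cdots K_{2r}$ is $\pm1$, this value is the same for all positively oriented
bases. Thus the form is a non-zero constant multiple of the volume form, and
$\wn(\gamma|_{S^{2r-1}})\neq0$.

If $d$ is even, $x$ is the antipodal map and has degree one. If $d$ is odd, consider
the preimages of $(0,-1,0,\ldots,0)$ under $x/|x|$. They satisfy $\tau=0$, so
$(\kappa,\sigma)$ is $(0,1)$ or $(1,0)$. The first case is impossible, since the
second component of $x$ would be positive. The second forces
$y=(0,1,0,\ldots,0)$. Near this point $y_1,y_3,\ldots,y_d,\tau$ are coordinates on
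$\partial\mathcal{P}$, and (\ref{x}) shows that $x/|x|$ is a local diffeomorphism
there. Hence the degree is $\pm1$.
\end{proof}

\subsection{The shift by two}

\begin{theorem}\label{main}
Let $\Omega$ be a non-empty bounded open subset of $\Hy^d$, $d\geq2$. Then
\begin{gather*}
 \mu_{k+2}\leq\lambda_k\qquad\mbox{for all }k\geq1.
\end{gather*}
\end{theorem}
\begin{proof}
Suppose that $\lambda_k<\mu_{k+2}$, and carry out the above constructions with some
$\lambda$ strictly between these two numbers. Let $E$ be the span of the first $k$
Dirichlet eigenfunctions. Then $Q$ is negative definite on $E\otimes\Sp$. Let $\Pi$
be the spectral projection of the Neumann Laplacian for $[0,\lambda]$, and let
$\mathcal{N}$ be its range. By the min-max principle $\dim\mathcal{N}\leq k+1$. By
the spectral theorem $Q(u)>0$ for every non-zero $u\in H^1(\Omega;\Sp)$ with
$\Pi u=0$.

Consider the linear maps
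\begin{gather*}
 G(p)=\Pi\,W_p:\ (E\oplus\C)\otimes\Sp\to\mathcal{N}\otimes\Sp,
 \qquad p\in\mathcal{P}.
\end{gather*}
They depend continuously on $p$ by Proposition \ref{continuity}. We claim that they
are injective. Let $u=W_p(\phi,v)$ satisfy $\Pi u=0$. By Proposition \ref{energy},
\begin{gather*}
 0\leq Q(u)\leq Q(\phi)\leq0 .
\end{gather*}
Hence $u=0$ and $\phi=0$. Then $e_pv=0$, and so $v=0$. This proves the claim.
Counting dimensions we find that $\dim\mathcal{N}=k+1$ and that every $G(p)$ is
invertible. After a choice of bases $G$ is a continuous map from $\mathcal{P}$ to a
general linear group. Therefore,
\begin{gather*}
 \wn(G|_{\partial\mathcal{P}})=0 .
\end{gather*}

For $p\in\partial\mathcal{P}$ define
\begin{gather*}
 P(p):E\oplus\C\to\mathcal{N},\qquad P(p)(\phi,z)=\Pi(\phi+z\psi_y).
\end{gather*}
By (\ref{boundary}),
\begin{gather*}
 G=(P\otimes1_{\Sp})\circ
 \Big(\big(1_E\otimes(1-y_1Z)\gamma(x)^{-1}\big)\oplus(1-y_1Z)^{-\alpha}\Big)
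\end{gather*}
on $\partial\mathcal{P}$. In particular $P$ is invertible. The maps $1-y_1Z$ and
$(1-y_1Z)^{-\alpha}$ are deformed to the identity through invertible maps by scaling
the skew-hermitian matrix $Z$ to zero. Thus (\ref{additive}) gives
\begin{gather}\label{final}
 2^{r-1}\,\wn(P)=k\,\wn(\gamma\circ x).
\end{gather}
This holds for every choice of $\gamma_2,\ldots,\gamma_{2r}$ in Section
\ref{symbols}. The left hand side does not depend on this choice. By Proposition
\ref{bott} the right hand side is non-zero and changes sign with $\gamma_{2r}$. This
is a contradiction.
\end{proof}

\begin{cor}
The inequality \textup{(\ref{LW})} holds for all non-empty bounded open sets in
$\Hy^2$. The shift by two cannot be replaced by a larger one.
\end{cor}
\begin{proof}
Only the second statement needs an argument. After rescaling, the metric on a
geodesic disc of radius $\varepsilon$ converges uniformly to the metric of the
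Euclidean unit disc as $\varepsilon\to0$. By the min-max principle
$\varepsilon^2\lambda_1\to j_{0,1}^2\approx5.78$ and
$\varepsilon^2\mu_4\to(j'_{2,1})^2\approx9.33$, where $j_{0,1}$ and $j'_{2,1}$ are
the first positive zeros of $J_0$ and $J_2'$. So $\mu_4>\lambda_1$ for small discs.
\end{proof}

\begin{rem}
The same rescaling shows that a shift which is valid for all bounded open sets in
$\Hy^d$ is valid for all bounded open sets in $\R^d$. For $d\geq3$ a proof of
\textup{(\ref{LW})} in $\Hy^d$ would therefore contain the Euclidean conjecture. We
leave this case open, as well as the question whether \textup{(\ref{ours})} is
always strict.
\end{rem}

\section{The Dirichlet-to-Neumann operator and nodal domains}

Suppose that $\partial\Omega$ is smooth and that $\lambda$ is not a Dirichlet
eigenvalue. The Dirichlet-to-Neumann operator at $\lambda$ sends the boundary value
of a solution of $-\mathrm{div}\,\nabla u=\lambda u$ to its outward normal
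derivative. By \cite{Fri,Maz} the number of its negative eigenvalues is
\begin{gather*}
 \#\{j:\mu_j<\lambda\}-\#\{j:\lambda_j<\lambda\}.
\end{gather*}
Applying Theorem \ref{main} to the largest $k$ with $\lambda_k<\lambda$ we obtain the
following.

\begin{cor}
On a smooth bounded domain in $\Hy^d$, $d\geq2$, the Dirichlet-to-Neumann operator
has at least two negative eigenvalues at every $\lambda>\lambda_1$ outside the
Dirichlet spectrum.
\end{cor}

It is well known that inequalities of this type restrict the nodal sets of Neumann
eigenfunctions (see for instance \cite{Roh}).

\begin{cor}
Let $\Omega\subset\Hy^d$, $d\geq2$, be bounded, open and connected. If a real Neumann
eigenfunction with eigenvalue $\mu_j$ has $k\geq1$ nodal domains with compact closure
in $\Omega$, then $k\leq j-3$.
\end{cor}
\begin{proof}
The restrictions of the eigenfunction to these nodal domains span a $k$-dimensional
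subspace of $H^1_0(\Omega)$ on which the Rayleigh quotient equals $\mu_j$. It contains
a non-zero function orthogonal to the first $k-1$ Dirichlet eigenfunctions, so
$\lambda_k\leq\mu_j$. In case of equality this function would be an eigenfunction with
compact support in $\Omega$, which is impossible by analyticity. Hence
$\mu_{k+2}\leq\lambda_k<\mu_j$, and $k+2<j$.
\end{proof}

In particular, every nodal domain of a second or third Neumann eigenfunction of a
bounded domain in hyperbolic space reaches the boundary.

\end{document}
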